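\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\NTP}{\ensuremath{\mathrm{NTP}_2}}
\newcommand{\TP}{\ensuremath{\mathrm{TP}_2}}
\newcommand{\ls}{\lesssim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{claimone}{Claim 1}
\newtheorem*{claimtwo}{Claim 2}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{expl}{Example}
\newtheorem*{nota}{Notation}

\title{Nilpotency in NTP$_2$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Almost centralizers are used to study groups whose theory does not have the tree property of the second kind. Every uniformly locally nilpotent subgroup of such a group is shown to be nilpotent, and every uniformly locally finite subgroup to be nilpotent-by-finite. In particular, $\omega$-categorical \NTP{} groups are nilpotent-by-finite, which settles a problem that was open even for NIP groups.
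\end{abstract}

\maketitle

\section{Introduction}

An $\omega$-categorical group is uniformly locally finite, and one expects it to be close to nilpotent as soon as its theory is tame. Baur, Cherlin and Macintyre \cite{BCM} and Felgner \cite{Fel} showed that it is nilpotent-by-finite if it is stable. Macpherson \cite{Mac} extended this to groups without the strict order property, which covers simple theories. In the presence of an order much less is known. Krupi\'nski \cite{Kru} proved that $\omega$-categorical NIP rings are nilpotent-by-finite, but for NIP groups he needed the extra assumption of finitely satisfiable generics. Generically stable groups were treated by Dobrowolski and Krupi\'nski \cite{DK}, and dp-minimal groups by Kaplan, Levi and Simon \cite{KLS}. Dobrowolski and Wagner \cite{DW} dealt with groups of finite burden, and extended the theorem on rings to the class of \NTP{} theories, which contains all simple and all NIP theories. As far as we know, the statement for groups has remained open, both for NIP and for \NTP. We prove it here: \emph{every $\omega$-categorical \NTP{} group is nilpotent-by-finite} (Theorem \ref{thm_omega}).

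The difficulty is solvability. Solvable $\omega$-categorical groups were analyzed by Archer and Macpherson \cite{AM}, but it is not known whether an $\omega$-categorical $p$-group can be perfect; this is the heart of Wilson's conjecture that locally nilpotent $\omega$-categorical groups are nilpotent \cite{Wil}. Our approach comes from Hempel's almost group theory \cite{Hem}, which builds on work of Palac\'in and Wagner \cite{PW}. Its central observation is that almost centralizing is a symmetric relation. Together with a three-subgroup lemma and a chain condition, this lets finitely many elements control the action of a whole group up to finite index. Section \ref{sec_ac} contains the versions of these tools that we need, for nilpotent groups and with explicit bounds.

The chain condition of \cite{Hem} fails in \NTP{} groups, where centralizers can form infinite descending chains with infinite indices. In Section \ref{sec_ntp} we replace it by a consequence of a lemma of Chernikov, Kaplan and Simon \cite{CKS}: a random tuple of bounded length controls, up to bounded index, at least half of a given family of centralizers. The lemma of \cite{CKS} was also the starting point for the definable envelopes of Hempel and Onshuus \cite{HO}.

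Section \ref{sec_nil} shows that uniformly locally nilpotent subgroups of \NTP{} groups are nilpotent. The new point is that one random tuple works at many levels of a chain of almost centralizers at once, and that the derived series provides such a chain whose terms are approximated by equations of a fixed shape. The same proof shows that $n$-Engel \NTP{} Lie algebras are nilpotent in every characteristic. For $\omega$-categorical NIP Lie algebras of characteristic $p>n$, this was recently obtained by d'Elb\'ee, Davoust and Tindzogho Ntsiri \cite[Corollary 4.14]{DDT}.

Finally, in Section \ref{sec_fin} we bound the index of the Fitting subgroup in the finite subgroups of a uniformly locally finite group, and deduce the main theorem. The classification of finite simple groups enters only in that section. The solution of the restricted Burnside problem is needed for some applications, but not for the $\omega$-categorical case.

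\begin{nota}
We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, and commutators are left-normed. The derived series of $P$ is $P=P^{(0)}\geq P^{(1)}\geq\cdots$. An abelian subgroup $V$ normalized by $P$ is regarded as a right $P$-module and written additively, so that $v(g-1)=[v,g]$. We put $[V,_0P]=V$ and $[V,_{i+1}P]=[[V,_iP],P]$. A \emph{measure} is a finitely supported probability measure. A group is \emph{uniformly locally nilpotent} (resp.\ \emph{uniformly locally finite}) if for each $d$ its $d$-generated subgroups are nilpotent of bounded class (resp.\ have bounded order).
\end{nota}

\section{Almost centralizers in nilpotent groups}\label{sec_ac}

Throughout this section, $P$ is a finitely generated nilpotent group and $V$ is a $P$-module. No model theory is involved.

\subsection{Preliminaries}

We need to keep track of the index in an almost containment.

\begin{defn}
For subgroups $X$ and $Y$ of an abelian group, we write $X\ls_b Y$ if $[X:X\cap Y]\leq b$.
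\end{defn}

\begin{remark}\label{rem_rules}
If $X\ls_b Y\ls_{b'}Z$ then $X\ls_{bb'}Z$. If $X\ls_b Y$ and $\varphi_1,\dots,\varphi_d$ are endomorphisms of the ambient group, then
\[
\bigcap_{i}\varphi_i^{-1}(X)\ \ls_{b^d}\ \bigcap_i\varphi_i^{-1}(Y).
\]
\end{remark}

The following properties can be found in \cite[Chapter 5]{Rob}.

\begin{fact}\label{fact_nil}
\begin{enumerate}
\item Every subgroup of $P$ is finitely generated.
\item If $L\leq P$ and $LP^{(1)}=P$, then $L=P$.
\item A maximal abelian normal subgroup of $P$ is its own centralizer.
\item If $[V,_mP]=0$, then $\gamma_m(P)$ acts trivially on $V$.
\end{enumerate}
\end{fact}

Since $P$ may be infinite, we need a substitute for the uniform measure. We build it from the random subproducts of \cite{BCFLS}.

\begin{lemma}\label{lem_measure}
There is a measure $\mu_P$ on $P$ such that, for every $s\geq0$, any subgroup $L$ not containing $P^{(s)}$ satisfies $\mu_P(L)\leq 2^{-s-1}$.
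\end{lemma}

\begin{proof}
Let $l$ be the derived length of $P$. For each $i<l$ choose generators $a_1,\dots,a_r$ of $P^{(i)}$ and put $g_i=a_1^{\varepsilon_1}\cdots a_r^{\varepsilon_r}$, where all exponents are chosen independently and uniformly in $\{0,1\}$. Suppose $P^{(i+1)}\leq M<P^{(i)}$. Some $a_j$ lies outside $M$, and changing $\varepsilon_j$ changes the coset $g_iM$. So $g_i$ lies in a given coset of $M$ with probability at most $1/2$.

Let $\mu_P$ be the distribution of $g=g_0g_1\cdots g_{l-1}$, and suppose $P^{(s)}\not\leq L$. For $i\leq s$ we have $P^{(i)}\not\leq L$, so by Fact \ref{fact_nil}(2) the group
\[
M_i=LP^{(i+1)}\cap P^{(i)}=(L\cap P^{(i)})P^{(i+1)}
\]
is proper in $P^{(i)}$. If $g\in L$, then $g_0\cdots g_i\in LP^{(i+1)}$ for every $i\leq s$. Once $g_0,\dots,g_{i-1}$ are given, the $i$th of these conditions confines $g_i$ to at most one coset of $M_i$. Hence all $s+1$ conditions hold with probability at most $2^{-s-1}$.
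\end{proof}

We fix such a measure for each finitely generated nilpotent group.

\subsection{Symmetry and the three-subgroup lemma}

The symmetry theorem \cite[Theorem 2.10]{Hem} says that if $P$ almost centralizes $W$, then $W$ almost centralizes $P$. In a nilpotent group the finite index on the side of $P$ can be traded for a bounded number of steps down the derived series. We obtain the bounds by a double count, as in P.~M.~Neumann's work on the commuting probability \cite{Neu}.

\begin{theorem}\label{thm_sym}
Let $W$ be a subgroup of $V$, not necessarily a submodule, and let $a\geq 0$ be an integer. Suppose that
\[
\mu_P\{g\in P: |W(g-1)|\leq 2^a\}\geq 1/2 .
\]
Then $W\ls_{2^{a+2}}C_V(P^{(a+2)})$.
\end{theorem}

\begin{proof}
Let $S$ be the finite set of all $g$ in the support of $\mu_P$ with $|W(g-1)|\leq 2^a$. As $[W:C_W(g)]=|W(g-1)|$, the group $W_0=C_W(S)$ has finite index in $W$. For $w\in W$ put $\rho(w)=\mu_P\{g\in S: wg=w\}$. This depends only on $w+W_0$, and its average over $W/W_0$ is
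\[
\sum_{g\in S}\frac{\mu_P(g)}{|W(g-1)|}\geq 2^{-a-1}.
\]
Since $\rho\leq1$, we have $\rho\geq 2^{-a-2}$ on a proportion at least $2^{-a-2}$ of the cosets of $W_0$. By Lemma \ref{lem_measure}, the stabilizer of any element of such a coset contains $P^{(a+2)}$. So the subgroup $C_W(P^{(a+2)})$ contains all these cosets, and its index in $W$ is at most $2^{a+2}$.
\end{proof}

Because the conclusion involves an ordinary centralizer, the ordinary three-subgroup lemma will suffice. We use it in the following form.

\begin{lemma}\label{lem_three}
Let $v\in V$. If $v(h-1)\in C_V(P^{(k)})$ for all $h\in P^{(k)}$, then $v\in C_V(P^{(k+1)})$.
\end{lemma}

\begin{proof}
For $h,h'\in P^{(k)}$ we have
\[
v(hh'-1)=v(h-1)h'+v(h'-1)=v(h-1)+v(h'-1).
\]
Thus $h\mapsto v(h-1)$ is a homomorphism from $P^{(k)}$ to an abelian group, and it vanishes on $P^{(k+1)}$.
\end{proof}

\subsection{Almost nilpotent actions}

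The next lemma will allow us to pass from an action that is nilpotent up to finite groups to one that is nilpotent of bounded length.

\begin{lemma}\label{lem_graded}
Let $k,N\geq1$. Suppose that $[V,_{k+N}P]\neq0$, and that $[V,_mP]=0$ for some $m$. Then there are $h_1,\dots,h_k\in P$ with
\[
|V(h_1-1)\cdots(h_k-1)|\geq N/2^k .
\]
\end{lemma}

\begin{proof}
Write $U_i=[V,_iP]$ and fix $i<N$. Since $U_{i+k}\neq U_{i+k+1}$, there is $v\in U_i$ such that the map
\[
P^k\to U_{i+k}/U_{i+k+1},\qquad (h_1,\dots,h_k)\mapsto v(h_1-1)\cdots(h_k-1)
\]
is nonzero. This map is a homomorphism in each variable. Choose $h_1,\dots,h_k$ independently according to $\mu_P$. Those $h_1$ for which the remaining map in $k-1$ variables vanishes form a proper subgroup, which has measure at most $1/2$. Repeating this for $h_2,\dots,h_k$, we see that the value is nonzero with probability at least $2^{-k}$.

Hence for some choice of $h_1,\dots,h_k$, the group $V(h_1-1)\cdots(h_k-1)$ meets $U_{i+k}\setminus U_{i+k+1}$ for at least $N/2^k$ values of $i$. These sets are disjoint.
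\end{proof}

\section{NTP$_2$ groups}\label{sec_ntp}

\begin{defn}
A formula $\varphi(x,\bar y)$ has \TP{} if in some model there is an array $(\bar b_{i,j})_{i,j<\omega}$ such that the formulas $\varphi(x,\bar b_{i,j})$ in each row are pairwise inconsistent, while $\{\varphi(x,\bar b_{i,f(i)}):i<\omega\}$ is consistent for every $f:\omega\to\omega$. A structure is \NTP{} if no formula has \TP{} in its theory.
\end{defn}

A group interpretable in an \NTP{} structure is itself \NTP. From now on, $G$ denotes an \NTP{} group. Its subgroups are not assumed to be definable. The hypothesis will be used only through the following lemma.

\begin{lemma}\label{lem_nt}
Let $t(x,\bar y)$ be a tuple of $r$ group words. There is an integer $n=n(t)\geq2$ for which the following do not exist: tuples $\bar b_1,\dots,\bar b_n$ in $G$ and sets $Z_1,\dots,Z_n\subseteq G^r$ of size $n$, such that for every choice of $z_i\in Z_i$ the system
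\[
t(x,\bar b_i)=z_i\qquad(1\leq i\leq n)
\]
has a solution in $G$.
\end{lemma}

\begin{proof}
The formulas $t(x,\bar b_i)=z$ for different $z$ are pairwise inconsistent. If such data existed for all $n$, then by compactness the formula $t(x,\bar y)=z$ would have \TP.
\end{proof}

\subsection{A substitute for the chain condition}

Fix a tuple $t$ of $r$ words and an abelian subgroup $V$ of $G$, and put $n=n(t)$.

\begin{defn}
A \emph{$t$-map} on $V$ is a homomorphism $V\to G^r$ of the form $v\mapsto t(v,\bar b)$. In a list $\varphi_1,\dots,\varphi_m$ of $t$-maps, the index $i$ is \emph{essential} if the image of $\bigcap_{j\neq i}\ker\varphi_j$ under $\varphi_i$ has at least $n$ elements.
\end{defn}

The next lemma and its corollary are the argument of Chernikov, Kaplan and Simon \cite{CKS}, applied inside $V$.

\begin{lemma}\label{lem_ess}
In any finite list of $t$-maps on $V$, fewer than $n$ indices are essential.
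\end{lemma}

\begin{proof}
Suppose that $1,\dots,n$ are essential. Let $Z_i$ consist of $n$ elements of $\varphi_i(\bigcap_{j\neq i}\ker\varphi_j)$. Given $z_i\in Z_i$, choose $v_i\in\bigcap_{j\neq i}\ker\varphi_j$ with $\varphi_i(v_i)=z_i$. Then $v=v_1+\dots+v_n$ satisfies $\varphi_i(v)=z_i$ for all $i\leq n$, contrary to Lemma \ref{lem_nt}.
\end{proof}

\begin{cor}\label{cor_dom}
Any finite list of $t$-maps on $V$ has a sublist of fewer than $n$ maps whose common kernel has finite image under every map of the original list.
\end{cor}

\begin{proof}
As long as at least $n$ maps remain, delete one whose index is not essential. Each deletion enlarges the common kernel by a finite index.
\end{proof}

The sublist in this corollary depends on the list, and the index is not uniformly bounded. Choosing the maps at random removes both defects, at the cost of controlling only half of them.

\begin{defn}
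Let $(\varphi_g)_{g\in S}$ be a family of $t$-maps on $V$ and let $\mu$ be a measure on $S$. A tuple $\bar g=(g_1,\dots,g_{4n})$ in $S$ is a \emph{good sample} if the group $W=\bigcap_i\ker\varphi_{g_i}$ satisfies
\[
\mu\{g\in S:|\varphi_g(W)|<n\}\geq1/2 .
\]
\end{defn}

\begin{prop}\label{prop_sample}
If $g_1,\dots,g_{4n}$ are chosen independently according to $\mu$, then they form a good sample with probability at least $1/2$.
\end{prop}

\begin{proof}
We use the leave-one-out argument familiar from learning theory. Choose one more independent element $g_{4n+1}$ and consider the list $\varphi_{g_1},\dots,\varphi_{g_{4n+1}}$. All indices are equally likely to be essential. So by Lemma \ref{lem_ess} the last one is essential with probability less than $n/(4n+1)<1/4$. On the other hand, given any first $4n$ entries that do not form a good sample, it is essential with probability greater than $1/2$.
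\end{proof}

\subsection{Actions of solvable groups}

For an abelian acting group, the following proposition is a counterpart of \cite[Lemma 4.3]{Hem}, which in turn follows \cite{PW}. We treat solvable groups by working in a ring of endomorphisms modulo those with finite image. This avoids quotients of $V$ that might not be definable.

\begin{prop}\label{prop_action}
Let $V$ be an abelian subgroup of $G$, and let $H$ be a solvable subgroup of $G$ normalizing $V$. Suppose that there is $e\geq 1$ with $V(h-1)^e=0$ for all $h\in H$. Then there is $k\geq 1$ such that $V(h_1-1)\cdots(h_k-1)$ is finite for all $h_1,\dots,h_k\in H$.
\end{prop}

\begin{proof}
We use induction on the derived length of $H$, the case $H=1$ being trivial. Let $R$ be the ring of endomorphisms of $V$ generated by $H$, acting on the right. The elements of $R$ with finite image form a two-sided ideal $F$. Let $I$ be the ideal generated by all $h-1$ with $h\in H$, and let $J$ be the ideal generated by all $f-1$ with $f\in H^{(1)}$. We put $I^0=J^0=R$.

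The ring $R/J$ is commutative. Since $(f-1)h=h(f^h-1)$, the ideal $J^a$ is generated as a left ideal by the products $(f_1-1)\cdots(f_a-1)$ with $f_i\in H^{(1)}$. The analogous statement holds for the powers of $I$. By the induction hypothesis, $J^l\subseteq F$ for some $l$. Applying the next claim $l$ times then gives $I^k\subseteq F$ for some $k$, as required.

\begin{claim}
If $I^mJ^{a+1}\subseteq F$, then $I^{m'}J^a\subseteq F$ for some $m'$.
\end{claim}

Let $t=[x,y,y_1,\dots,y_a]$ and $n=n(t)$. We show that $m'=m+ne$ works. Fix a product $j=(f_1-1)\cdots(f_a-1)$ with $f_i\in H^{(1)}$, and put
\[
A=\{x\in R: I^mxj\subseteq F\}.
\]
It suffices to prove that $I^{ne}\subseteq A$. The set $A$ is a left ideal containing $J$. Hence it is a two-sided ideal and $R/A$ is commutative.

Let $h_1,\dots,h_{ne}\in H$. The endomorphisms $(h_i-1)j$ are $t$-maps. By Corollary \ref{cor_dom} there is a set $S\subseteq\{h_1,\dots,h_{ne}\}$ with $|S|<n$ such that
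\[
W=\bigcap_{g\in S}\ker\big((g-1)j\big)
\]
has finite image under each $(h_i-1)j$. Suppose that $r\in R$ satisfies $r(g-1)j\in F$ for all $g\in S$. Then $W\cap Vr$ has finite index in $Vr$, and so $r(h_i-1)j\in F$ for all $i$. Taking $r=yx$, with $y$ ranging over $I^m$, we obtain for every $x\in R$:
\[
x(g-1)\in A\text{ for all }g\in S\quad\Longrightarrow\quad x(h_i-1)\in A\text{ for all }i .
\]
Let $\mathfrak a$ and $\mathfrak b$ be the ideals of $R/A$ generated by the $g-1$ with $g\in S$ and by the $h_i-1$, respectively. We have just shown that whatever annihilates $\mathfrak a$ annihilates $\mathfrak b$. By commutativity, $\mathfrak a^{u+1}\mathfrak b^{w}=0$ therefore implies $\mathfrak a^{u}\mathfrak b^{w+1}=0$. Now $\mathfrak a$ has fewer than $n$ generators, each with $e$th power zero, so $\mathfrak a^{ne}=0$. It follows that $\mathfrak b^{ne}=0$, and in particular $(h_1-1)\cdots(h_{ne}-1)\in A$. This proves the claim and the proposition.
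\end{proof}

\section{Locally nilpotent subgroups of NTP$_2$ groups}\label{sec_nil}

Our aim is to bound the class of a nilpotent subgroup of $G$ in terms of the classes of its subgroups on a fixed number of generators. We begin with the derived length.

It would be natural to climb the series of iterated almost centralizers, as in \cite{Hem}. However, the equations describing its terms become longer at each step, so that the sample size in Proposition \ref{prop_sample} grows. We use the centralizers of the terms of the derived series instead. All of them can be approximated by centralizers of tuples of the same length.

\begin{prop}\label{prop_derived}
There is an integer $d\geq2$, depending only on $G$, with the following property. For every $c\geq1$ there is a bound on the derived length of those finitely generated nilpotent subgroups of $G$ whose $d$-generated subgroups all have class at most $c$.
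\end{prop}

\begin{proof}
Put
\[
\begin{aligned}
t_1&=[x,y], & d_1&=4n(t_1),\\
t_2&=\big([x,y,y_1],\dots,[x,y,y_{d_1}]\big), & d_2&=4n(t_2),
\end{aligned}
\]
and let $d=d_2+1$. Choose an integer $a$ with $2^a\geq\max(n(t_1),n(t_2))$, and put $s=2a+5$. None of these numbers depends on $c$.

Let $P$ be a subgroup as in the statement, and let $V$ be a maximal abelian normal subgroup of $P$. The groups $C_k=C_V(P^{(k)})$ form an ascending chain of $P$-submodules of $V$.

\begin{claimone}
For each $k$ there is a $d_1$-tuple $\bar f_k$ in $P^{(k)}$ such that $D_k=C_V(\bar f_k)$ satisfies
\[
C_k\leq D_k\ls_{2^{a+2}}C_{k+a+2}.
\]
\end{claimone}

Apply Proposition \ref{prop_sample} to the $t_1$-maps $v\mapsto v(f-1)$, for $f\in P^{(k)}$, and to the measure $\mu_{P^{(k)}}$. Let $\bar f_k$ be a good sample. Clearly $C_k\leq D_k$. The set of all $f\in P^{(k)}$ with $|D_k(f-1)|\leq2^a$ has measure at least $1/2$. Now Theorem \ref{thm_sym}, applied to the group $P^{(k)}$, proves Claim 1.

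\medskip

For $g\in P$, consider the $t_2$-map $\varphi_{k,g}(v)=t_2(v,g,\bar f_k)$ on $V$. Its kernel is $\{v: v(g-1)\in D_k\}$. We call a tuple $\bar g\in P^{d_2}$ \emph{$k$-good} if it is a good sample for the family $(\varphi_{k,g})_{g\in P}$ and the measure $\mu_P$. We also put
\[
W_k(\bar g)=\{v\in V: v(g_i-1)\in D_k\text{ for all }i\leq d_2\}.
\]

\begin{claimtwo}
If $\bar g$ is $k$-good, then $W_k(\bar g)\ls_{2^s}C_{k+s}$.
\end{claimtwo}

Write $W=W_k(\bar g)$. For all $g$ in a set of measure at least $1/2$ we have
\[
W(g-1)\ \ls_{2^a}\ D_k\ \ls_{2^{a+2}}\ C_{k+a+2}.
\]
So Theorem \ref{thm_sym} applies, with $2a+2$ in place of $a$, to the image of $W$ in the $P$-module $V/C_{k+a+2}$. It gives a subgroup of $W$, of index at most $2^{2a+4}$, all of whose elements $v$ satisfy
\[
v(h-1)\in C_{k+a+2}\qquad\text{for all }h\in P^{(2a+4)}.
\]
Put $l=k+2a+4$. Then $v(h-1)\in C_l$ for all $h\in P^{(l)}$, so $v\in C_{l+1}=C_{k+s}$ by Lemma \ref{lem_three}. This proves Claim 2.

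\medskip

By Proposition \ref{prop_sample}, for each $k$ a random tuple is $k$-good with probability at least $1/2$. Hence some tuple $\bar g$ is $k$-good for at least $c$ of the $2c$ values $k=0,s,2s,\dots,(2c-1)s$. Fix this tuple, and let $k_1<\dots<k_c$ be such values. Define
\[
S_0=0,\qquad S_r=\{v\in V: v(g_i-1)\in S_{r-1}\text{ for all }i\leq d_2\}.
\]
For each $v\in V$ the group $\langle v,g_1,\dots,g_{d_2}\rangle$ has class at most $c$. Therefore $S_c=V$.

Put $b_0=1$ and $b_r=2^sb_{r-1}^{d_2}$. We show by induction that
\[
S_r\ls_{b_r}C_{k_r+s}\qquad(1\leq r\leq c).
\]
First, $S_{r-1}\ls_{b_{r-1}}D_{k_r}$. This is trivial for $r=1$, and otherwise follows from the induction hypothesis and $C_{k_{r-1}+s}\leq C_{k_r}\leq D_{k_r}$. Then Remark \ref{rem_rules} and Claim 2 give
\[
S_r\ \ls_{b_{r-1}^{d_2}}\ W_{k_r}(\bar g)\ \ls_{2^s}\ C_{k_r+s},
\]
which completes the induction.

In particular, $V/C_{2cs}$ has order at most $b=b_c$, a number depending only on $G$ and $c$. So $P$ acts on it through a solvable group of order at most $b^b$. Let $l=\max(b^b,2cs)$. Then $P^{(l)}$ acts trivially on $V/C_l$, and Lemma \ref{lem_three} yields $V=C_{l+1}$. By Fact \ref{fact_nil}(3) we get $P^{(l+1)}\leq V$, and thus $P^{(l+2)}=1$.
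\end{proof}

\begin{theorem}\label{thm_nil}
Let $G$ be an \NTP{} group. There is an integer $d$ such that for every $c\geq 1$ there is $K$ with the following property: a locally nilpotent subgroup of $G$ whose $d$-generated subgroups have class at most $c$ is nilpotent of class at most $K$.

In particular, every uniformly locally nilpotent subgroup of $G$ is nilpotent.
\end{theorem}

\begin{proof}
Take $d$ from Proposition \ref{prop_derived} and fix $c$. It is enough to bound the class of the finitely generated nilpotent subgroups $P$ whose $d$-generated subgroups have class at most $c$. Let $V$ be a maximal abelian normal subgroup of such a group. If $[V,_mP]=0$, then $\gamma_m(P)\leq V$ by Fact \ref{fact_nil}, and so $\gamma_{2m}(P)=1$. Thus we only need a bound on $m$.

Suppose there is none, and for each $i$ choose such a pair $P_i,V_i$ with $[V_i,_iP_i]\neq0$. Let $H$ and $V$ be the ultraproducts of the $P_i$ and of the $V_i$ along a non-principal ultrafilter. They are subgroups of an ultrapower of $G$, which is again \NTP. The group $H$ is solvable by Proposition \ref{prop_derived}. It normalizes the abelian group $V$, and $V(h-1)^c=0$ for all $h\in H$ because $d\geq2$. By Proposition \ref{prop_action} there is $k$ such that $V(h_1-1)\cdots(h_k-1)$ is finite for all $h_1,\dots,h_k\in H$.

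However, for $i>k$, Lemma \ref{lem_graded} provides $h_{1,i},\dots,h_{k,i}\in P_i$ with
\[
|V_i(h_{1,i}-1)\cdots(h_{k,i}-1)|\geq(i-k)/2^k .
\]
For the corresponding elements of $H$, the group $V(h_1-1)\cdots(h_k-1)$ is infinite by \L o\'s's theorem. This is a contradiction.
\end{proof}

For the applications we quote two consequences of Zelmanov's work \cite{Zel1,Zel2}. The statement on groups is due to Wilson \cite{Wil2}.

\begin{fact}\label{fact_engel}
A finitely generated residually finite $n$-Engel group is nilpotent. A finitely generated $n$-Engel Lie algebra over a field is nilpotent.
\end{fact}

\begin{cor}
\begin{enumerate}
\item An $\aleph_0$-saturated locally nilpotent \NTP{} group is nilpotent.
\item A locally nilpotent $n$-Engel subgroup of an \NTP{} group is nilpotent.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases the group is uniformly locally nilpotent. In (1) this follows from saturation. For (2), divide the free group of rank $d$ by the intersection of all normal subgroups with nilpotent $n$-Engel quotient. The result is residually finite and $n$-Engel, hence nilpotent. Its class bounds the class of every $d$-generated nilpotent $n$-Engel group.
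\end{proof}

The proof of Theorem \ref{thm_nil} also applies to Lie rings.

\begin{theorem}
Every uniformly locally nilpotent subring of an \NTP{} Lie ring is nilpotent. In particular, an $n$-Engel Lie algebra over any field is nilpotent if its underlying Lie ring is \NTP.
\end{theorem}

\begin{proof}
In Sections \ref{sec_ac} and \ref{sec_ntp}, Proposition \ref{prop_derived} and Theorem \ref{thm_nil}, replace group words by Lie polynomials and the operator $g-1$ by $v\mapsto[v,g]$. Replace subgroups of $P$ by subrings and normal subgroups by ideals; subgroups of $V$ remain additive subgroups. A finitely generated nilpotent Lie ring is finitely generated as an additive group, and Fact \ref{fact_nil} holds for it.

Four steps need a comment. In Lemma \ref{lem_measure}, products become sums of additive generators. In Theorem \ref{thm_sym}, the stabilizer of $w$ becomes the subring $\{g:[w,g]=0\}$. Lemma \ref{lem_three} is immediate from the Jacobi identity. In Proposition \ref{prop_action}, $R$ is the unital ring generated by the operators $v\mapsto[v,h]$. The commutator of the operators of $f$ and $h$ is the operator of $[f,h]$, which gives both the commutativity of $R/J$ and the description of $J^a$. The other steps are unchanged.

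For the last assertion, Fact \ref{fact_engel} applied to the free $d$-generated $n$-Engel algebra over the given field shows that an $n$-Engel Lie algebra is uniformly locally nilpotent.
\end{proof}

\section{Locally finite subgroups of NTP$_2$ groups}\label{sec_fin}

In this section we put $n=n([x,y])$, as given by Lemma \ref{lem_nt} for the \NTP{} group $G$. To reduce the locally finite case to Theorem \ref{thm_nil}, we need some finite group theory. Part (1) below is Thompson's critical subgroup theorem \cite[Theorem 5.3.11]{Gor}, and (2) and (3) are in \cite[Sections 8.3 and 6.5]{KS}. Part (4) depends on the classification of finite simple groups \cite{AG}.

\begin{fact}\label{fact_fin}
\begin{enumerate}
\item A finite $p$-group has a characteristic subgroup of class at most $2$ on which every nontrivial $p'$-automorphism acts nontrivially.
\item If an elementary abelian $q$-group $E$ acts on a finite $p$-group $Y$, where $p\neq q$, then $Y$ is generated by the subgroups $C_Y(K)$ with $[E:K]\leq q$.
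\item Let $P$ be a finite group. Its components, that is, its subnormal quasisimple subgroups, commute pairwise. An element that centralizes the Fitting subgroup $F(P)$ and all components lies in $F(P)$.
\item Every finite simple group, and hence every finite quasisimple group, is generated by two elements.
\end{enumerate}
\end{fact}

The next two lemmas exclude large direct products and large coprime actions.

\begin{lemma}\label{lem_blocks}
Let $w_1,\dots,w_r,g_1,\dots,g_r\in G$ and put $z_i=[w_i,g_i]$. Suppose that the $z_i$ are pairwise distinct and that
\[
[w_i,g_j]=[z_i,g_j]=[z_i,w_j]=1\qquad\text{whenever }i\neq j .
\]
Then $r<n^2$.
\end{lemma}

\begin{proof}
Otherwise choose disjoint sets $B_1,\dots,B_n$ of $n$ indices each. Let $b_s$ be the product of the $g_j$ with $j\in B_s$, in any order. Then $w_i^{b_s}=w_iz_i$ for $i\in B_s$, and $w_i^{b_s}=w_i$ otherwise. Given $i_s\in B_s$ for each $s$, put $w=w_{i_1}\cdots w_{i_n}$. As $z_{i_s}$ commutes with the other factors, we get $[w,b_s]=z_{i_s}$ for all $s$. This contradicts Lemma \ref{lem_nt}, with $Z_s=\{z_i:i\in B_s\}$.
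\end{proof}

\begin{lemma}\label{lem_coprime}
Let $O$ be a finite $p$-subgroup of $G$ and let $q\neq p$ be a prime. Then every elementary abelian $q$-subgroup $E$ of $N_G(O)/C_G(O)$ has rank less than $2n^2$.
\end{lemma}

\begin{proof}
We first treat a special case.

\begin{claim}
If $O$ has class at most $2$ and $E$ centralizes $O^{(1)}$, then the rank $r$ of $E$ is less than $n^2$.
\end{claim}

Consider the subgroups $K$ of index $q$ in $E$ such that $E$ acts nontrivially on $C_O(K)$. By Fact \ref{fact_fin}(2), their intersection centralizes $O$ and so is trivial. Choose $K_1,\dots,K_r$ among them with trivial intersection, and a basis $a_1,\dots,a_r$ of $E$ such that $a_j\in K_i$ exactly when $j\neq i$. Let $g_i\in N_G(O)$ represent $a_i$, and choose $w_i\in C_O(K_i)$ with $z_i=[w_i,g_i]\neq1$.

Since $C_O(K_i)$ is $E$-invariant, it contains $z_i$. So for $i\neq j$, both $w_i$ and $z_i$ commute with $g_j$. Moreover
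\[
[w_i,w_j]=[w_i,w_j]^{g_i}=[w_iz_i,w_j]=[w_i,w_j][z_i,w_j],
\]
which gives $[z_i,w_j]=1$. Finally, suppose $z_i=z_j$. Then $g_i$ commutes with $z_i$, so that $w_i=w_i^{g_i^q}=w_iz_i^q$. This is impossible, as $z_i$ is a nontrivial $p$-element. The claim now follows from Lemma \ref{lem_blocks}.

In general, let $Y\leq O$ be given by Fact \ref{fact_fin}(1), and let $E_0=C_E(Y^{(1)})$. The claim applies to $E/E_0$ acting on the abelian group $Y^{(1)}$, and to $E_0$ acting on $Y$.
\end{proof}

\begin{prop}\label{prop_fitting}
Let $H$ be a uniformly locally finite subgroup of $G$. There is $b$ such that every finite subgroup of $H$ has a nilpotent normal subgroup of index at most $b$.
\end{prop}

\begin{proof}
Let $P\leq H$ be finite. Here ``bounded'' means bounded independently of $P$. Note that $H$ has finite exponent $e$, so that only the primes dividing $e$ play a role.

In each component $L_i$ of $P$ choose $w_i$ and $g_i$ with $[w_i,g_i]\notin Z(L_i)$. Since distinct components commute, these commutators are distinct, and Lemma \ref{lem_blocks} shows that there are fewer than $n^2$ components. Each has bounded order by Fact \ref{fact_fin}(4). So they generate a normal subgroup of bounded order, whose centralizer $C$ has bounded index in $P$.

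Fix a prime $p$ dividing $e$, and put $\overline P=P/C_P(O_p(P))$. For $q\neq p$, Lemma \ref{lem_coprime} shows that the abelian $q$-subgroups of $\overline P$ have order at most $e^{2n^2}$. By Fact \ref{fact_nil}(3), its Sylow $q$-subgroups then have bounded order. Hence a Sylow $p$-subgroup has bounded index in $\overline P$, and so does its core $O_p(\overline P)$. Let $P_p$ be the preimage of $O_p(\overline P)$ in $P$.

The normal subgroup $N=C\cap\bigcap_pP_p$ has bounded index in $P$. We check that it is nilpotent. By Fact \ref{fact_fin}(3), the group $Z=C_N(F(P))$ is contained in $F(P)$, so it is abelian. The quotient $N/Z$ embeds in the product of the $p$-groups $P_p/C_P(O_p(P))$, so it is nilpotent. Thus $SZ$ is normal in $N$ for any Sylow $p$-subgroup $S$ of $N$. For $q\neq p$ we have $S\leq P_q$, and therefore $S$ centralizes $O_q(P)$. Hence $SZ$ is the direct product of $S$ and the $p'$-part of $Z$. It follows that $S$ is characteristic in $SZ$, and normal in $N$.
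\end{proof}

\begin{theorem}\label{thm_fin}
Every uniformly locally finite subgroup of an \NTP{} group is nilpotent-by-finite.
\end{theorem}

\begin{proof}
Let $H\leq G$ be uniformly locally finite. For each finite $P\leq H$, let $N_P$ be a nilpotent normal subgroup of index at most $b$, as in Proposition \ref{prop_fitting}. Let $d$ be as in Theorem \ref{thm_nil}. The $d$-generated subgroups of the $N_P$ have bounded order, hence bounded class. So all $N_P$ have class at most some $K$.

Being locally finite, $H$ embeds in an ultraproduct of its finite subgroups. The corresponding ultraproduct of the $N_P$ is a normal subgroup of index at most $b$ and of class at most $K$. Its intersection with $H$ is the required subgroup.
\end{proof}

We can now prove the result announced in the introduction.

\begin{theorem}\label{thm_omega}
Every $\omega$-categorical \NTP{} group is nilpotent-by-finite. If it is locally nilpotent, then it is nilpotent.
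\end{theorem}

\begin{proof}
Let $\bar a$ be a $d$-tuple. For distinct elements $g$ of $\langle\bar a\rangle$, the tuples $(\bar a,g)$ have distinct types. By the Ryll-Nardzewski theorem there are only finitely many $(d+1)$-types, so the group is uniformly locally finite, and Theorem \ref{thm_fin} applies. If it is also locally nilpotent, then it is uniformly locally nilpotent, and Theorem \ref{thm_nil} applies.
\end{proof}

Thus Wilson's conjecture holds for \NTP{} groups. By Zelmanov's solution of the restricted Burnside problem \cite{Zel1,Zel2}, a locally finite group of finite exponent is uniformly locally finite. So Theorem \ref{thm_fin} also has the following consequence.

\begin{cor}
A locally finite subgroup of finite exponent of an \NTP{} group is nilpotent-by-finite.
\end{cor}

We close with three standard examples that delimit these results.

\begin{expl}
The group of continuous functions from the Cantor set to $A_5$ is $\omega$-categorical and not nilpotent-by-finite, so \NTP{} cannot be dropped. For odd $p$, an infinite extraspecial group of exponent $p$ is $\omega$-categorical and has a simple theory, but is not abelian-by-finite. So ``nilpotent'' cannot be improved to ``abelian'' in Theorem \ref{thm_omega}. Finally, the locally dihedral $2$-group is a locally nilpotent, non-nilpotent subgroup of the stable group $\mathrm{GL}_2(\mathbb C)$, so uniformity is needed in Theorem \ref{thm_nil}.
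\end{expl}

\end{document}
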